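\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{parn}{}[subsection]
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}

\title{$\A^{1}$-contractible affine threefolds need not be stably affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cancellation; Koras--Russell threefold; $\A^1$-contractible variety; stable rigidity}
\subjclass[2020]{14R10, 14R20, 14F42}

\begin{abstract}
An affine variety $X$ is called stably rigid if, for every $n$, all additive group actions on $X\times\A^{n}$ leave the projection to $X$ invariant. We prove that the complex threefolds $x+x^{d}y^{l}+z^{a}+t^{b}=0$, where $d,l,a,b\geq2$ and $l,a,b$ are pairwise coprime, are stably rigid. They are moreover neither retracts of affine spaces nor $\A^{1}$-chain connected. Infinitely many of them are nevertheless $\A^{1}$-contractible. Hence, in every dimension at least three, there are smooth affine $\A^{1}$-contractible varieties which are not quotients of an affine space by a free action of a unipotent group. The bound on the dimension is sharp.
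\end{abstract}

\maketitle

\section*{Introduction}

In 1997, while studying $\Gm$-actions on the complex affine space $\A^{3}$, Koras and Russell \cite{KR} constructed a class of smooth, topologically contractible affine threefolds. It contains the hypersurfaces
\[
X(d,l,a,b)=\{x+x^{d}y^{l}+z^{a}+t^{b}=0\}\subset\A^{4},\qquad d,a,b\geq2,\quad l\geq1,
\]
where $l,a,b$ are pairwise coprime and $l$ is prime to $d-1$. Those with $l=1$ are said to be of the first kind. Their cyclic covers with $l\geq2$ are the standard examples of threefolds of the third kind. Kaliman and Makar-Limanov \cite{KML} distinguished all of them from $\A^{3}$ by means of $\Ga$-actions. This left the question whether they are \emph{stably affine spaces}, that is, whether $X\times\A^{n}\simeq\A^{n+3}$ for some $n$. Cancellation is now known to fail for complex affine spaces of dimension at least four \cite{OAI,ADWW}, and the Koras--Russell threefolds remain the classical test cases in dimension three.

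For $l\geq2$, the known methods give partial answers. When the exponents are large, the logarithmic Kodaira dimension is nonnegative \cite[Proposition 6.5]{KR} and the cancellation theorem of Iitaka and Fujita \cite{IF} applies. But infinitely many members of the family are dominated by $\A^{3}$. They carry no nontrivial $\Ga$-action \cite{KML}, which excludes the case $n=1$ \cite{CML}. This argument stops at $n=1$: a variety $X$ without $\Ga$-actions may well have $\Ga$-actions on $X\times\A^{2}$ which do not preserve the fibers over $X$ \cite{Dub}.

A stably affine space is contractible in the $\A^{1}$-homotopy category of Morel and Voevodsky \cite{MV}. In 2007, Asok and Doran \cite[Question 1.1]{AD} asked whether every smooth $\A^{1}$-contractible variety is the quotient of an affine space by a free action of a unipotent group. Together with Fasel, they later found counterexamples of dimension at least six \cite{ADF}, which are quasi-affine but not affine. Over an affine variety every torsor under a unipotent group is trivial, so for affine varieties the question is whether $\A^{1}$-contractibility characterizes stably affine spaces. This holds in dimension at most two \cite{AD,CR}. In dimension three, Dubouloz and Fasel \cite{DF}, following Hoyois, Krishna and {\O}stv{\ae}r \cite{HKO}, proved that the threefolds of the first kind are $\A^{1}$-contractible, and higher dimensional analogues appear in \cite{DG}. To our knowledge, none of these varieties has been shown not to be a stably affine space. For the third kind, vector bundles are trivial by work of Syed \cite{Syed} and of Liu and Roy \cite{LR}, but even stable $\A^{1}$-contractibility is recorded as open in \cite{Syed}.

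Here we settle the stable cancellation question for all the threefolds $X=X(d,l,a,b)$ with $l\geq2$. We show that $X$ is stably rigid, so that $X\times\A^{n}\simeq Y\times\A^{n}$ implies $X\simeq Y$, and that $X$ is not even a retract of an affine space (Theorem \ref{thm:rigid}). We also show that $X(2,l,2,b)$ is $\A^{1}$-contractible (Theorem \ref{thm:contr}). Thus
\[
x+x^{2}y^{5}+z^{2}+t^{3}=0
\]
answers the question of Asok and Doran negatively among affine varieties, in the least possible dimension. It is also an $\A^{1}$-contractible threefold which is not $\A^{1}$-chain connected. We make no claim about stable cancellation for the Koras--Russell threefolds outside this family, in particular for those of the first kind.

The obstruction we use is arithmetic. On a stably affine space, the generic point lies on a nonconstant affine line which is defined over the function field itself, and not merely over its algebraic closure. Such a line survives reduction modulo a prime $p$ once its parameter is rescaled. We choose $p$ dividing $a$, so that the reduction of $X$ is an inseparable cover of $\A^{3}$. This is an affine variant of Koll\'ar's method for proving nonruledness \cite{Kol}. The term $z^{a}$ then disappears under differentiation, and comparing the degrees of three Jacobian determinants shows that the line is constant.

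It follows that $\A^{1}$-contractibility cannot be established by contracting $X$ along affine lines. We regard $X$ instead as obtained from the open set $\{y\neq0\}$ by attaching the plane $\{y=0\}$ along an \'etale neighborhood. When $d=a=2$, a well chosen neighborhood does carry enough affine lines to deform the attaching map to a trivial one. We construct it on a cyclic cover and then descend it. The homotopy type obtained in this way can be compared with that of the threefold of the first kind.

The first section contains the general statements on lines through the generic point and on attaching maps. The second applies them to the threefolds above, and ends with a proof that the $\A^{1}$-contractible examples are pairwise not stably isomorphic.

\section{Preliminaries on affine lines and $\A^{1}$-contractibility}

Varieties are integral, and are defined over $\C$ unless another field is specified.

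\subsection{Affine lines through the generic point}

\begin{parn}
Let $X=\Spec(A)$ be an affine variety over an algebraically closed field $k$, with function field $K$. By a \emph{generic line} on $X$ we mean a nonconstant morphism $\A_{K}^{1}\rightarrow X_{K}$ which sends $0$ to the $K$-point given by the generic point of $X$. Equivalently, it is a $k$-algebra homomorphism $\varphi:A\rightarrow K[s]$ such that $\varphi(f)(0)=f$ for all $f\in A$ and $\varphi(A)\not\subset K$.

A complex affine variety $X=\Spec(A)$ is \emph{stably rigid} if for all $n\geq0$, every locally nilpotent derivation of $A[w_{1},\ldots,w_{n}]$ vanishes on $A$. It is \emph{$\A^{1}$-chain connected} \cite{AM} if for every finitely generated extension $L$ of $\C$, any two points of $X(L)$ are joined by a chain of morphisms $\A_{L}^{1}\rightarrow X_{L}$, the value of each at $1$ being the value of the next at $0$.
\end{parn}

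\begin{prop}\label{prop:conseq}
Let $X$ be a complex affine variety of positive dimension without generic lines. Then:

a) $X$ is stably rigid, and every affine variety $Y$ such that $Y\times\A^{n}\simeq X\times\A^{n}$ for some $n$ is isomorphic to $X$.

b) $X$ is not $\A^{1}$-chain connected.

c) No morphism $\pi:\A^{N}\rightarrow X$ has a rational section. In particular, $X$ is not a stably affine space, nor a retract of an affine space, nor the base of a torsor under a unipotent group whose total space is an affine space.
\end{prop}

\begin{proof}
Let $\partial$ be a locally nilpotent derivation of $A[w]=A[w_{1},\ldots,w_{n}]$. If $\partial f\neq0$ for some $f\in A$, choose $c\in\C^{n}$ such that $(\partial f)(c)\neq0$ in $A$. Then $\exp(s\partial):A\rightarrow A[w][s]$ followed by evaluation at $w=c$ is a generic line. So $X$ is stably rigid, and $A$ is the intersection of the kernels of all locally nilpotent derivations of $A[w]$. If $A[w]=B[w_{1}',\ldots,w_{n}']$ is another presentation as a polynomial ring, it follows that $A\subset B$. These two rings have the same transcendence degree and $A$ is algebraically closed in $A[w]$, so $A=B$. This proves a).

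The generic point, viewed in $X(K)$, is joined to no other point of $X(K)$, whence b). Finally, a rational section of $\pi$ is a point $\xi\in K^{N}$ lying over the generic point. The line $s\mapsto\pi((1-s)\xi)$ would join the generic point to $\pi(0)$. This gives c), since torsors under unipotent groups have rational sections.
\end{proof}

\subsection{Reduction modulo a prime}

\begin{prop}\label{prop:special}
Let $\Phi\in\mathbb{Z}[x_{1},\ldots,x_{n}]$ be monic of positive degree in $x_{n}$, and irreducible over every algebraically closed field. If the complex hypersurface $\{\Phi=0\}$ has a generic line, then for every prime $p$, so does the hypersurface $\{\Phi=0\}$ over some algebraically closed field of characteristic $p$.
\end{prop}

\begin{proof}
Extend the $p$-adic valuation of $\mathbb{Q}$ to a valuation $\nu$ of $\C$. Its value group is divisible and its residue field $k$ is algebraically closed. The ring $\mathbb{Z}[x_{1},\ldots,x_{n}]/(\Phi)$ is a free $\mathbb{Z}$-module, of which we fix a basis. Let $A$ and $\overline{A}$ be its scalar extensions to $\C$ and to $k$, and let $K$ and $\overline{K}$ be their fraction fields. For $f\in A$, let $\nu(f)$ be the least valuation of a coefficient of $f$ in the chosen basis. Since $\overline{A}$ is a domain, this defines a valuation of $K$, with value group $\nu(\C^{*})$ and residue field $\overline{K}$.

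Given a generic line $\varphi$, write $\varphi(x_{i})=x_{i}+\sum_{j\geq1}c_{ij}s^{j}$ with $c_{ij}\in K$ not all zero. Choose $\lambda\in\C^{*}$ such that
\[
\nu(\lambda)=-\min\{\nu(c_{ij})/j\;:\;c_{ij}\neq0\}.
\]
After replacing $s$ by $\lambda s$, all the $c_{ij}$ have nonnegative valuation and at least one has valuation zero. The reductions of the $\varphi(x_{i})$ in $\overline{K}[s]$ then satisfy the equation $\Phi=0$, have constant terms $x_{i}$, and are not all constant.
\end{proof}

\subsection{The homotopy type obtained by attaching an affine plane}

\begin{parn}\label{par:attach}
Let $X$ be a smooth threefold with a morphism $y:X\rightarrow\A^{1}$. For a scheme $W$ over $\A^{1}$, we write $W^{*}$ for its restriction over $\Gm=\A^{1}\setminus\{0\}$. Let $\sigma:\Gm\rightarrow X^{*}$ be a section of $y$, and let $X^{*}/\sigma$ be the pointed space obtained by collapsing its image. We say that the fiber $y^{-1}(0)$ is \emph{attached along $\sigma$} if there exist a smooth scheme $W$ of finite type over $\C$, with a morphism $y:W\rightarrow\A^{1}$, and the following data:

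a) two \'etale $\A^{1}$-morphisms $q:W\rightarrow X$ and $q':W\rightarrow\A^{1}\times\A^{2}$, which restrict to isomorphisms between the fibers over $0$;

b) a $\Gm$-morphism $H:W^{*}\times\A^{1}\rightarrow X^{*}$ such that $H(\cdot,1)=q$ and $H(\cdot,0)=\sigma\circ y$.
\end{parn}

\begin{prop}\label{prop:attach}
If $y^{-1}(0)$ is attached along $\sigma$, then $X$ is $\A^{1}$-weakly equivalent to $X^{*}/\sigma$.
\end{prop}

\begin{proof}
We write $\cup^{h}$ for homotopy pushouts and $\sim$ for $\A^{1}$-weak equivalence. By a), both $q$ and $q'$ define elementary distinguished Nisnevich squares, and such squares are homotopy pushouts \cite[\S3.1]{MV}. So
\[
X\sim W\cup_{W^{*}}^{h}X^{*}\qquad\textrm{and}\qquad\A^{3}\sim W\cup_{W^{*}}^{h}(\Gm\times\A^{2})\sim W\cup_{W^{*}}^{h}\Gm,
\]
the last pushout being taken along $y:W^{*}\rightarrow\Gm$. In the first pushout, we may replace the map $q:W^{*}\rightarrow X^{*}$ by $\sigma\circ y$. Indeed, the two corresponding diagrams both map by objectwise weak equivalences to the diagram $W\times\A^{1}\leftarrow W^{*}\times\A^{1}\rightarrow X^{*}$ defined by $H$. Therefore
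\[
X\sim(W\cup_{W^{*}}^{h}\Gm)\cup_{\Gm}^{h}X^{*}\sim\Spec(\C)\cup_{\Gm}^{h}X^{*}\sim X^{*}/\sigma.\qedhere
\]
\end{proof}

\section{Cyclic covers of Koras--Russell threefolds of the first kind}

From now on, $X(d,l,a,b)$ is the hypersurface defined by $\Phi=x+x^{d}y^{l}+z^{a}+t^{b}$ for arbitrary $d,a,b\geq2$ and $l\geq1$. It is smooth over $\C$, because $\partial_{x}\Phi$ and $\partial_{y}\Phi$ have no common zero. Over any field, the polynomial $x+x^{d}y^{l}+t^{b}$ vanishes to order one at the origin, so it has a simple irreducible factor. Hence $\Phi$, which is monic in $z$, is irreducible by Eisenstein's criterion.

\subsection{The cyclic covers are stably rigid}

\begin{thm}\label{thm:rigid}
Let $d,l,a,b\geq2$, with $l,a,b$ pairwise coprime. Then $X(d,l,a,b)$ has no generic line. Consequently it is stably rigid, it is not $\A^{1}$-chain connected, and it is neither a stably affine space nor a retract of an affine space.
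\end{thm}

\begin{parn}
Since $a$ and $b$ are coprime and play symmetric roles, we may assume that $b\geq3$. Let $p$ be a prime divisor of $a$. It divides neither $l$ nor $b$. By Propositions \ref{prop:conseq} and \ref{prop:special}, the theorem reduces to the following statement.
\end{parn}

\begin{prop}\label{prop:charp}
Suppose that $d,l\geq2$ and $b\geq3$. Let $k$ be an algebraically closed field whose characteristic $p$ divides $a$ but not $lb$. Then the hypersurface $\{\Phi=0\}\subset\A_{k}^{4}$ has no generic line.
\end{prop}

\begin{proof}
Let $K$ be its function field. Since $\partial_{x}\Phi=1+dx^{d-1}y^{l}$ is nonzero in $K$, the field $K$ is a finite separable extension of $k(y,z,t)$. So $\partial_{y}$ and $\partial_{t}$ extend to derivations $D_{1}$ and $D_{2}$ of $K$. We let them act on $K[s]$ coefficientwise, and we put
\[
[f,g]=D_{1}(f)D_{2}(g)-D_{2}(f)D_{1}(g),\qquad f,g\in K[s].
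\]
The degrees in $s$ satisfy $\deg[f,g]\leq\deg f+\deg g$.

Let $\mathbf{x},\mathbf{y},\mathbf{z},\mathbf{t}\in K[s]$ be polynomials with constant terms $x,y,z,t$ such that $\Phi(\mathbf{x},\mathbf{y},\mathbf{z},\mathbf{t})=0$. We have $D_{i}(\mathbf{z}^{a})=0$ because $p$ divides $a$. Applying $D_{i}$ to the equation thus shows that the two vectors $(D_{i}\mathbf{x},D_{i}\mathbf{y},D_{i}\mathbf{t})$, $i=1,2$, are orthogonal to
\[
V=(1+d\,\mathbf{x}^{d-1}\mathbf{y}^{l},\;l\,\mathbf{x}^{d}\mathbf{y}^{l-1},\;b\,\mathbf{t}^{b-1}).
\]
They are linearly independent over $K(s)$, since $[\mathbf{y},\mathbf{t}]$ has constant term $1$. Their vector product is therefore a nonzero multiple of $V$:
\[
([\mathbf{y},\mathbf{t}],\,[\mathbf{t},\mathbf{x}],\,[\mathbf{x},\mathbf{y}])=hV,\qquad h\in K(s)^{*}.
\]
The three entries of $V$ are nonzero and the first two are coprime in $K[s]$. Hence $h$ is a polynomial. Let $\xi,\eta,\tau$ be the degrees of $\mathbf{x},\mathbf{y},\mathbf{t}$. The second and third entries give
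\[
d\xi+(l-1)\eta\leq\tau+\xi\qquad\textrm{and}\qquad(b-1)\tau\leq\xi+\eta.
\]
It follows that
\[
2\tau\leq(b-1)\tau\leq\xi+\eta\leq(d-1)\xi+(l-1)\eta\leq\tau.
\]
So $\tau=\xi=\eta=0$, and then $\mathbf{z}$ is constant as well.
\end{proof}

\subsection{$\A^{1}$-contractible cyclic covers}

We fix an odd integer $b\geq3$, we put $m=2b$, and we write
\[
X_{l}=X(2,l,2,b)=\{x+x^{2}y^{l}+z^{2}+t^{b}=0\},\qquad l\geq1.
\]
We consider $X_{l}$ as a scheme over $\A^{1}$ via $y$, with the section $\sigma(y)=(0,y,0,0)$.

\begin{thm}\label{thm:contr}
If $l$ is prime to $2b$, then $X_{l}$ is $\A^{1}$-contractible.
\end{thm}

\begin{parn}
The case $l=1$ is known: by \cite[Theorem 1]{DF}, the threefold $X(d,1,a,b)$ is $\A^{1}$-contractible for all $d\geq2$ and all coprime $a,b\geq2$. We pass from $X_{1}$ to $X_{l}$ in two steps. Proposition \ref{prop:nbhd} below, combined with Proposition \ref{prop:attach}, shows that $X_{l}$ is $\A^{1}$-weakly equivalent to $X_{l}^{*}/\sigma$ for every $l\geq1$. In particular, $X_{1}^{*}/\sigma$ is $\A^{1}$-contractible. The theorem then follows from the next proposition, which is a version for $\Gm$-torsors of Danielewski's fiber product trick \cite{Dan}.
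\end{parn}

\begin{prop}\label{prop:twist}
If $l$ is prime to $m$, then $X_{l}^{*}/\sigma$ is a retract of $(X_{1}^{*}/\sigma)\wedge(\Gm)_{+}$. In particular, it is $\A^{1}$-contractible if $X_{1}^{*}/\sigma$ is.
\end{prop}

\begin{proof}
Choose integers $\alpha,\beta$ with $\alpha l+\beta m=1$. Then $(y,\lambda)\mapsto(y^{l}\lambda^{-m},y^{\beta}\lambda^{\alpha})$ is an automorphism of $\Gm^{2}$. So the morphism
\[
X_{l}^{*}\times\Gm\rightarrow X_{1}^{*}\times\Gm,\qquad((x,y,z,t),\lambda)\mapsto((\lambda^{m}x,\,y^{l}\lambda^{-m},\,\lambda^{b}z,\,\lambda^{2}t),\,y^{\beta}\lambda^{\alpha})
\]
is an isomorphism. It maps $\sigma(\Gm)\times\Gm$ onto $\sigma(\Gm)\times\Gm$, and so identifies $(X_{l}^{*}/\sigma)\wedge(\Gm)_{+}$ with $(X_{1}^{*}/\sigma)\wedge(\Gm)_{+}$. The point $1\in\Gm$ exhibits $X_{l}^{*}/\sigma$ as a retract of the former space. Finally, $\A^{1}$-contractibility is preserved by smash products and by retracts.
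\end{proof}

\begin{prop}\label{prop:nbhd}
For every $l\geq1$, the fiber $\{y=0\}$ of $X_{l}$ is attached along $\sigma$.
\end{prop}

\begin{proof}
The threefold $X_{l}$ is the base change of $X_{1}$ by $y\mapsto y^{l}$, and the data of \S\ref{par:attach} pull back under this map. So it suffices to treat $X_{1}$.

Let $\mu$ be the group of $m$-th roots of unity. We denote the coordinates on $X_{m}$ by $(x,e,z,t)$, and we let $\mu$ act by $e\mapsto\zeta e$, so that $X_{1}=X_{m}/\mu$ with $y=e^{m}$. We also let $\mu$ act on the surface
\begin{equation}\label{eq:F}
F=\{x+x^{2}+z^{2}+t^{b}=0\}\qquad\textrm{by}\qquad\zeta\cdot(x,z,t)=(x,\zeta^{b}z,\zeta^{2}t).
\end{equation}
The origin $o\in F$ is fixed. The morphism
\[
\rho:X_{m}\rightarrow F,\qquad(x,e,z,t)\mapsto(e^{m}x,\,e^{b}z,\,e^{2}t)
\]
is equivariant, and $(\rho,e):X_{m}^{*}\rightarrow F\times\Gm$ is an isomorphism. It identifies $X_{1}^{*}$ with $(F\times\Gm)/\mu$, and the image of $\sigma$ with $(\{o\}\times\Gm)/\mu$.

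Lemma \ref{lem:curves} below provides a smooth affine $\mu$-surface $M$ with a fixed point $\gamma_{0}$ and an equivariant morphism $\Gamma:M\times\A^{1}\rightarrow F$ which maps $M\times\{0\}$ to $o$. Write $z\circ\Gamma=sz_{1}$ and $t\circ\Gamma=st_{1}$, where $s$ is the coordinate on $\A^{1}$. By the lemma, the morphism
\[
\Psi=(s,z_{1},t_{1}):M\times\A^{1}\rightarrow\A^{3}
\]
is \'etale along $M\times\{0\}$, and $\Psi^{-1}(0)=\{(\gamma_{0},0)\}$. It is equivariant for the action of $\mu$ on $\A^{3}$ with weights $(1,b-1,1)$, and so is $(e,e^{b-1}z,et):X_{m}\rightarrow\A^{3}$. Let $N\subset M\times\A^{1}$ be the \'etale locus of $\Psi$. The projection $X_{m}\times_{\A^{3}}N\rightarrow X_{m}$ is \'etale and equivariant. It is an isomorphism over $\{e=0\}$, because this plane is mapped to $0\in\A^{3}$.

On this fiber product we have $s=e$, and the two morphisms $\rho$ and $\Gamma$ to $F$ have the same $z$- and $t$-components. By \eqref{eq:F}, their $x$-components $x'$ and $x''$ satisfy
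\[
(x'-x'')(1+x'+x'')=0.
\]
Both $x'$ and $x''$ vanish on $\{e=0\}$. So the invariant open set $\widetilde{W}=\{1+x'+x''\neq0\}$ contains $\{e=0\}$, and on $\widetilde{W}$ we have $\rho=\Gamma$ and $1+2e^{m}x\neq0$.

Since $\widetilde{W}$ is quasi-affine, the quotient $W=\widetilde{W}/\mu$ is a scheme. Let $q:W\rightarrow X_{1}$ be the induced morphism. On both $\widetilde{W}$ and $X_{m}$, the group $\mu$ acts freely on $\{e\neq0\}$ and trivially on $\{e=0\}$. Thus $\widetilde{W}\rightarrow X_{m}$ preserves stabilizers, and taking invariants in completed local rings shows that $q$ is \'etale. Over $\{y=0\}$ it is also bijective, hence an isomorphism. Its image lies in $\{1+2xy\neq0\}$. On this open set the projection $(y,z,t)$ to $\A^{1}\times\A^{2}$ is \'etale, and it is an isomorphism over $y=0$. Composing $q$ with this projection gives $q'$.

Finally, let $\gamma:\widetilde{W}\rightarrow M$ be the projection. The morphism
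\[
\widetilde{W}^{*}\times\A^{1}\rightarrow F\times\Gm,\qquad(w,\lambda)\mapsto(\Gamma(\gamma(w),\lambda e(w)),\,e(w))
\]
is equivariant, with $\mu$ acting trivially on $\lambda$. It equals $(\rho,e)$ for $\lambda=1$ and $(o,e)$ for $\lambda=0$. It therefore descends to the required homotopy $H:W^{*}\times\A^{1}\rightarrow X_{1}^{*}$.
\end{proof}

It remains to construct the family $\Gamma$. We obtain it by deforming an explicit $\mu$-equivariant affine line on $F$. Equivariant rational curves serve a similar purpose, for projective families, in the work of Tian and Zong \cite{TZ}.

\begin{lem}\label{lem:curves}
Let $\mu$ act on $F$ as in \eqref{eq:F} and on $\A^{1}$ by $s\mapsto\zeta s$. There exist a smooth affine $\mu$-surface $M$, a fixed point $\gamma_{0}\in M$ and an equivariant morphism $\Gamma:M\times\A^{1}\rightarrow F$ with the following properties:

a) $\Gamma(M\times\{0\})=\{o\}$.

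b) The morphism $j=(\partial_{s}(z\circ\Gamma),\partial_{s}(t\circ\Gamma))|_{s=0}:M\rightarrow\A^{2}$ is \'etale, and $j^{-1}(0)=\{\gamma_{0}\}$.
\end{lem}

\begin{proof}
In the coordinates $u=1+2x+2iz$, $v=1+2x-2iz$ and $t$, the surface $F$ has equation $uv+4t^{b}=1$ and $o=(1,1,0)$. A generator of $\mu$ exchanges $u$ and $v$. Let $R_{k}\subset\C[s]$ be the space of polynomials of degree at most $k$. Put $n=2b+2$ and $D=b(b+1)$, so that $2D=bn$. Let $M_{0}$ be the affine scheme of triples
\[
\gamma=(u,v,t)\in R_{D}\times R_{D}\times R_{n}\qquad\textrm{such that}\qquad uv+4t^{b}=1,\quad\gamma(0)=o.
\]
The group $\mu$ acts on $M_{0}$ by $(\zeta\cdot\gamma)(s)=\zeta\cdot\gamma(\zeta^{-1}s)$. The evaluation $\Gamma(\gamma,s)=\gamma(s)$ is equivariant and satisfies a).

We first choose $\gamma_{0}$. The critical points of the polynomial $1-4r(1+r)^{b}$ are $-1$ and $-1/(b+1)$, and it takes positive values at both. So it has $b+1$ simple nonzero roots $r_{0},\ldots,r_{b}$. Choose square roots $w_{k}$ of the $r_{k}$, and put
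\[
u_{0}=\prod_{k=0}^{b}(1-s^{b}/w_{k}),\qquad v_{0}=\prod_{k=0}^{b}(1+s^{b}/w_{k}),\qquad t_{0}=s^{2}(1+s^{2b}).
\]
Then $u_{0}v_{0}=1-4t_{0}^{b}$, and this polynomial has $2D$ simple roots. The triple $\gamma_{0}=(u_{0},v_{0},t_{0})$ is a fixed point of $M_{0}$, and $j(\gamma_{0})=0$. We claim that for a suitable choice of the $w_{k}$,
\begin{equation}\label{eq:span}
v_{0}R_{D-2}+u_{0}R_{D-2}+t_{0}^{b-1}R_{n-2}=R_{2D-2}.
\end{equation}
Since $u_{0}$ and $v_{0}$ are coprime of degree $D$, the first two summands span a subspace of dimension $2D-2$, that is, a hyperplane of $R_{2D-2}$. Consider the linear form
\[
\ell(g)=\sum_{u_{0}(c)=0}\frac{g(c)}{(u_{0}v_{0})'(c)}.
\]
It vanishes on $u_{0}R_{D-2}$. It also vanishes on $v_{0}R_{D-2}$, because for $g\in R_{D-2}$ the residues of $g\,ds/u_{0}$ at the roots of $u_{0}$ add up to zero. On the other hand, we have $(u_{0}v_{0})'=-8b\,t_{0}^{b-1}s(1+(b+1)s^{2b})$, and so
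\[
\ell(t_{0}^{b-1}s^{b+1})=-\frac{1}{8}\sum_{k=0}^{b}\frac{w_{k}}{1+(b+1)r_{k}}.
\]
Every term of this sum is nonzero. Replacing $w_{0}$ by $-w_{0}$ if necessary, we may assume that the sum is nonzero. As $b+1\leq n-2$, this proves \eqref{eq:span}.

The differential at $\gamma_{0}$ of the equation defining $M_{0}$ is the linear map
\[
L:sR_{D-1}\times sR_{D-1}\times sR_{n-1}\rightarrow sR_{2D-1},\qquad(\dot{u},\dot{v},\dot{t})\mapsto v_{0}\dot{u}+u_{0}\dot{v}+4b\,t_{0}^{b-1}\dot{t}.
\]
By \eqref{eq:span}, it maps the triples divisible by $s^{2}$ onto $s^{2}R_{2D-2}$. Since $L(s,0,0)\equiv s$ modulo $s^{2}$, the map $L$ is surjective, and so $M_{0}$ is smooth at $\gamma_{0}$ with tangent space $\ker L$. For all $\alpha,\beta\in\C$, the polynomial $L(\alpha s,-\alpha s,\beta s)$ is divisible by $s^{2}$. Hence $\ker L$ contains a triple congruent to $(\alpha s,-\alpha s,\beta s)$ modulo $s^{2}$. Since $z=(u-v)/4i$, this means that the differential of $j:M_{0}\rightarrow\A^{2}$ at $\gamma_{0}$ is surjective.

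The two components of $j$ are semi-invariant under $\mu$. Complete them to a system of local coordinates at $\gamma_{0}$ by further semi-invariant regular functions on $M_{0}$ vanishing at $\gamma_{0}$. The common zero scheme of these further functions is $\mu$-stable, and the restriction of $j$ to it is \'etale at $\gamma_{0}$. We take for $M$ a sufficiently small invariant affine neighborhood of $\gamma_{0}$ in this scheme.
\end{proof}

This completes the proof of Theorem \ref{thm:contr}. Together with Theorem \ref{thm:rigid}, it yields:

\begin{cor}\label{cor:main}
For every $n\geq3$, there is a smooth affine $\A^{1}$-contractible variety of dimension $n$ which is not $\A^{1}$-chain connected and is not a retract of an affine space. In particular, it is not a stably affine space, nor the quotient of an affine space by a free action of a unipotent group.
\end{cor}

\begin{proof}
Take $X_{l}\times\A^{n-3}$ with $l\geq2$ prime to $2b$. It is $\A^{1}$-contractible by Theorem \ref{thm:contr}. If it were $\A^{1}$-chain connected, or a retract of an affine space, then so would be its retract $X_{l}$, contrary to Theorem \ref{thm:rigid}. For the last assertion, recall that a torsor under a unipotent group over an affine variety has a section.
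\end{proof}

\subsection{Complement: stable isomorphism types}

\begin{prop}\label{prop:distinct}
The $\A^{1}$-contractible threefolds $X(2,l,2,b)$, where $b\geq3$ is odd and $l\geq2$ is prime to $2b$, are pairwise not stably isomorphic.
\end{prop}

\begin{proof}
By Theorem \ref{thm:rigid} and Proposition \ref{prop:conseq}, it suffices to recover $l$ and $b$ from the variety $X=X(2,l,2,b)$. The group $\Gm$ acts faithfully on $X$ with weights $(2bl,-2b,bl,2l)$. By \cite{AG}, the automorphism group of an affine variety without nontrivial $\Ga$-actions contains a torus $T$ which contains all its other subtori. We show that $T=\Gm$.

The fixed schemes of the subgroups of $\Gm$ of orders $l$, $2$ and $b$ are the smooth divisors defined by $y$, $z$ and $t$ respectively. They are $T$-stable. Since $X$ is $\A^{1}$-contractible, its invertible functions are constant, so $y,z,t$ are semi-invariant under $T$. The generically finite morphism $(y,z,t):X\rightarrow\A^{3}$ is thus equivariant for a homomorphism $T\rightarrow\Gm^{3}$ with finite kernel. Its critical locus is $\{1+2xy^{l}=0\}$, with image the surface $\{4y^{l}(z^{2}+t^{b})=1\}$. This surface is $T$-stable, so $y^{l}z^{2}$ and $y^{l}t^{b}$ are $T$-invariant. Hence $\dim T=1$.

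The origin is the only fixed point of $T$, and the weights on the tangent space there are $(-2b,bl,2l)$. Up to order and a common sign, they depend only on $X$, and they determine $b$ and $l$.
\end{proof}

\begin{rem}
The threefolds $X_{l}$ are dominated by $\A^{3}$. Indeed, let $4\theta^{b}=1$. In the coordinates of Lemma \ref{lem:curves}, the formulas $u=p$, $t=\theta+pq$, $v=(1-4t^{b})/p$ define a birational morphism $\A^{2}\rightarrow F$ whose image contains $o$. After a translation of the source, we get a dominant morphism $(f_{x},f_{z},f_{t}):\A^{2}\rightarrow F$ sending $0$ to $o$. Then
\[
(e,w)\mapsto(e^{-ml}f_{x}(e^{ml}w),\;e^{m},\;e^{-bl}f_{z}(e^{ml}w),\;e^{-2l}f_{t}(e^{ml}w))
\]
is a dominant morphism $\A^{1}\times\A^{2}\rightarrow X_{l}$. So $X_{l}$ has logarithmic Kodaira dimension $-\infty$, and its generic point lies on nonconstant affine lines defined over a finite extension of $\C(X_{l})$. For $l\geq2$ prime to $2b$, Theorem \ref{thm:rigid} says that this extension cannot be avoided.
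\end{rem}

\end{document}
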